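\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
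\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfU}{\mathbf{U}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\FP}{\mathit{FP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\typ}{typ}
\DeclareMathOperator{\ray}{ray}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\cham}{ch}

\begin{document}

\title[A quantitative Rank Theorem]{Distortion and filling functions of\\ arithmetic approximate lattices:\\ A quantitative Rank Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bfG$ be an isotropic, absolutely almost simple group over a global field, let $S$ be any finite non-empty set of places, and let $d$ be the sum of the local ranks. We show that the $S$-arithmetic approximate group $\bfG(\calO_S)$ is undistorted up to dimension $d-1$, with Euclidean filling functions in this range, and is distorted in dimension $d$. If $S$ contains an infinite place, it is of type $F_\infty$ and its filling function in dimension $d$ is exponential. This strengthens and reproves the Rank Theorem of Bux--K\"ohl--Witzel and Hartnick--Witzel. For $S$-arithmetic groups of any characteristic it proves the conjecture of Bux--Wortman on the distortion dimension and the conjecture of Bestvina--Eskin--Wortman on Euclidean isoperimetric inequalities.
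\end{abstract}

\maketitle

\section{Introduction}

\subsection{A quantitative Rank Theorem}
Let $\bfG$ be a non-commutative, absolutely almost simple, isotropic group over a global field $k$, and let $S$ be a finite non-empty set of places. The rational points of $\bfG$ which, at the places outside $S$, lie in a fixed compact symmetric identity neighborhood form the \emph{$S$-arithmetic approximate group} $\Lambda=\bfG(\calO_S)$. It is an approximate lattice in $G=\prod_{s\in S}\bfG(k_s)$, see \cite{BjH18,HW22}. If $S$ contains all infinite places, it is commensurable to the usual $S$-arithmetic group. The group $G$ acts on a product $X$ of symmetric spaces and Euclidean buildings of rank
\[
d=\sum_{s\in S}\rk_{k_s}\bfG .
\]

The Rank Theorem says that $\Lambda$ is of type $F_{d-1}$ but not of type $\FP_d$, provided that $S$ contains no infinite place. It is due to Bux, K\"ohl and Witzel \cite{BKW13} for function fields, where the negative part goes back to Bux and Wortman \cite{BW07}, and to Hartnick and Witzel \cite{HW22} for number fields. If $k$ is a number field and $S$ contains all infinite places, then $\Lambda$ is of type $F_\infty$ by Borel and Serre \cite{BS76}. Hartnick and Witzel expected that one infinite place suffices for type $F_\infty$. They also suggested that $d$ is then the dimension in which the filling functions change from polynomial to exponential.

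We prove these statements together with a linear volume estimate which underlies the positive half of the Rank Theorem. To formulate it, fix $o\in X$ and put
\[
\tau(x):=1+\dist(x,\Lambda.o),\qquad X(r):=\{x\in X\mid \tau(x)\le r\}\quad(r\ge1).
\]
Following \cite{BW07}, we call $\Lambda$ \emph{undistorted up to dimension $n$} if for every $r$ there are $r'$ and $C$ with the following property. For $1\le m\le n$ and every Lipschitz map $f\colon D^m\to X$ with $f(\partial D^m)\subseteq X(r)$, there is a Lipschitz map $f'\colon D^m\to X(r')$ with the same boundary values and $\vol f'\le C\vol f+C$.

Let $\delta^m_{r,r'}(V)$ be the supremum, over Lipschitz $m$-spheres in $X(r)$ of volume at most $V$, of the infimal volume of a Lipschitz $(m+1)$-ball in $X(r')$ filling the sphere. We write $\delta^m_\Lambda\asymp F$ if, for all large $r$ and all $r'$ large in terms of $r$, there is a $C$ with $F(V/C)\le\delta^m_{r,r'}(V)\le F(CV)$ for all large $V$. For groups this describes the growth of the usual $m$th Dehn function (Remark~\ref{rem:intrinsic}).

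\begin{theorem}[Quantitative Rank Theorem]\label{thm:main}
Let $k$ be a global field, let $S$ be any finite non-empty set of places, and let $\bfG$, $\Lambda$ and $d$ be as above.
\begin{enumerate}[\upshape(i)]
\item $\Lambda$ is undistorted up to dimension $d-1$, but not up to dimension $d$.
\item $\delta^m_\Lambda\asymp V^{(m+1)/m}$ for $1\le m\le d-2$.
\item If $S$ contains no infinite place, then $\Lambda$ is of type $F_{d-1}$ but not of type $\FP_d$.
\item If $S$ contains an infinite place, then $\Lambda$ is of type $F_\infty$. If moreover $d\ge2$, then $\delta^{d-1}_\Lambda\asymp\exp(V^{1/(d-1)})$.
\end{enumerate}
\end{theorem}

Part (iii) is the Rank Theorem; here only the proof is new. The volume estimates also hold for integral cycles and chains in place of spheres and balls (Remark~\ref{rem:chains}). Together with \cite{HW22}, the following consequence completes the determination of the finiteness properties of $S$-arithmetic approximate subgroups of reductive groups.

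\begin{corollary}\label{cor:reductive}
Let $\bfG$ be a reductive group over a number field, and let $S$ be a finite set of places containing an infinite place. Then $\bfG(\calO_S)$ is of type $F_\infty$.
\end{corollary}

\subsection{The case of $S$-arithmetic groups}
For $S$-arithmetic groups, part (i) of Theorem~\ref{thm:main} is the conjecture of Bux and Wortman \cite{BW07} on the distortion dimension; see also the statement in \cite{LY17}. The upper bound in (ii) is Conjecture~3 of Bestvina, Eskin and Wortman \cite{BEW13}. In particular, the Dehn function is quadratic whenever $d\ge3$. This applies to $\SL_n(\mathbb F_q[t])$ for $n\ge4$ and to $\SL_n(\Z[1/p])$ for $n\ge3$.

Undistortedness in dimension one is the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR00}. Its analogue for approximate lattices appears in \cite{HW22} as a question of Machado; see \cite{Mac23} for a theorem of this type. In higher dimensions, Leuzinger and Young \cite{LY21} proved undistortedness and determined the filling functions up to dimension $d$ when $k$ is a number field and $S$ consists exactly of the infinite places.

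In the presence of finite places much less was known. Bestvina, Eskin and Wortman \cite{BEW13} obtained polynomial bounds for fillings of dimension less than $\abs S$. Young \cite{You14} obtained Euclidean bounds for groups of $k$-rank one over function fields. Taback \cite{Tab03} showed that $\mathrm{PSL}_2(\Z[1/p])$ has exponential Dehn function. Recently Sauer and Weis \cite{SW26} extended the range of polynomial bounds over number fields. For $\SL_n(\Z[1/p])$ they bound homological fillings polynomially up to dimension $n-2$. Theorem~\ref{thm:main} shows that for this group fillings are Euclidean up to dimension $2n-3$ and exponential in dimension $2n-2$.

\subsection{A random retraction}
The positive part of Theorem~\ref{thm:main}(i) comes from a statement which involves no fillings. We write $\lip\rho(x)$ for the infimum of the Lipschitz constants of a map $\rho$ on neighborhoods of $x$, and $\calH^n$ for Hausdorff measure.

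\begin{theorem}[Random retraction]\label{thm:retraction}
For every $r\ge1$ there are constants $r',C$, a random closed set $Z\subseteq X\smallsetminus X(r)$ and a random locally Lipschitz map $\rho\colon X\smallsetminus Z\to X(r')$ such that
\begin{enumerate}[\upshape(i)]
\item $\rho$ is the identity on $X(r)$, and $\dist(x,\rho(x))\le C\tau(x)$ for all $x\notin Z$;
\item each compact set $E\subseteq X$ with $\calH^d(E)=0$ is almost surely disjoint from $Z$;
\item $\EE[\lip\rho(x)^{d-1}]\le C$ for every $x\in X$.
\end{enumerate}
\end{theorem}

Consequently, Lipschitz manifolds of dimension less than $d$ and of any topological type can be pushed into $X(r')$, relative to $X(r)$, at the cost of a bounded factor in volume.

\subsection{Comparison to Leuzinger--Young}
Our strategy is that of \cite{LY21}: push a filling along random geodesic rays, show that its distance from $\Lambda.o$ has exponential moments, and remove the remaining excursions using a polynomial filling inequality. Leuzinger and Young suggested that their methods might extend to $S$-arithmetic groups. They use equidistribution of smooth densities and a retraction of $X$ onto the thick part. By the Rank Theorem, such a retraction cannot exist without an infinite place.

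Our proof differs in three ways. First, equidistribution is replaced by a non-divergence estimate valid over all local fields. We prove it by the height function method of Eskin--Margulis--Mozes and Eskin--Margulis \cite{EMM98,EM04}; compare also \cite{KT07}. Second, our random directions are \emph{equivariant} functions of independent random group elements. Their law is therefore almost invariant under small elements of $G$, and no other regularity is needed. Third, polynomial fillings are obtained by halving the distance to $\Lambda.o$ repeatedly, using the Lov\'asz Local Lemma. This step takes the place of the Morse theory in \cite{BKW13,HW22}.

The use of Whitney covers and Nagata dimension follows \cite{LS05,You14}. Our random partitions of unity are a version of the Federer--Fleming averaging argument \cite{FF60}.

\subsection{Open problems}
We bound volumes linearly but Lipschitz constants only polynomially, and we do not know whether an $L$-Lipschitz $m$-sphere in $X(r)$, $m\le d-2$, always has a $CL$-Lipschitz filling in $X(r')$. We work with the original Lipschitz form of the Bux--Wortman conjecture, and do not treat the variant \cite[Conjecture~2]{BEW13} in which volume is the number of vertices of a triangulation. Finally, for $m\ge d$ and in the presence of an infinite place, we obtain only the upper bound $\exp(CV^{1/m})$ for $\delta^m_\Lambda$.

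\subsection{Organization of the article}
Section~\ref{sec:geometry} collects the metric tools. In Section~\ref{sec:height} we derive a height function from reduction theory, and in Section~\ref{sec:nondiv} we use it to prove non-divergence. Random directions are constructed in Section~\ref{sec:directions}. Section~\ref{sec:retractions} contains the proof of Theorem~\ref{thm:retraction}, and a deterministic retraction for the case of an infinite place. Section~\ref{sec:spheres} provides the spheres needed for the lower bounds. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Corollary~\ref{cor:reductive} in Section~\ref{sec:reductive}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Lipschitz geometry of the model space}\label{sec:geometry}

\subsection{The setting}
The following convention is in force until the end of Section~\ref{sec:proof}.

\begin{convention}\label{conv}
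\begin{enumerate}
\item $k$ is a global field with adele ring $\A$ and normalized absolute values $\abs{\cdot}_s$, and $S$ is a finite non-empty set of places.
\item $\bfG$ is a connected, non-commutative, absolutely almost simple, $k$-isotropic $k$-group. We write $\bfG(\A)=G\times G^S$ with $G=\prod_{s\in S}\bfG(k_s)$, and identify $G$ with $G\times\{1\}$.
\item $W\subseteq G^S$ is a compact symmetric identity neighborhood, and $\Lambda$ is the projection of $\bfG(k)\cap(G\times W)$ to $G$.
\item $X=\prod_{s\in S}X_s$, where $X_s$ is the symmetric space or Bruhat--Tits building of $\bfG(k_s)$. The symbols $o$, $d$, $\tau$, $X(r)$ are as in the introduction.
\item Unless stated otherwise, $c$ and $C$ are positive constants depending only on these data and on auxiliary choices made once and for all. They may change from line to line. We write $t_+=\max(t,0)$.
\end{enumerate}
\end{convention}

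The space $X$ is proper and CAT(0), and $\tau$ is $1$-Lipschitz. An \emph{apartment} of $X$ is a product of maximal flats of the symmetric spaces and apartments of the buildings; it is isometric to $\R^d$. The unimodular group $G$ acts continuously, properly and cocompactly on $X$. Thus $G$ is compactly generated and the orbit map is a quasi-isometry. It follows that balls in $G$ have at most exponential volume growth, and that
\begin{equation}\label{eq:norm}
\log\norm{g^{\pm1}}\le C(1+\dist(o,g.o))\qquad(g\in G)
\end{equation}
in any fixed linear representation of $\bfG$.

By \cite[Proposition~2.23]{HW22}, $\Lambda$ is of type $F_n$ (respectively $\FP_n$) if and only if for every $r$ there is an $r'$ such that $X(r)\to X(r')$ is trivial on $\pi_i$ (respectively $\tilde H_i$) for all $i\le n-1$.

\subsection{Volumes}
For a Lipschitz map $f$ from a compact $m$-manifold or an $m$-simplex to a metric space, let $\mu_f$ be the measure on the target with density $\#f^{-1}(x)$ with respect to $\calH^m$. Its total mass is $\vol f$. If $\rho$ is locally Lipschitz near the image of $f$, then
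\begin{equation}\label{eq:vol}
\vol(\rho\circ f)\le\int(\lip\rho)^m\,d\mu_f .
\end{equation}
If $\rho,\rho'$ are two such maps with values in $X$, the geodesic homotopy from $\rho\circ f$ to $\rho'\circ f$ is Lipschitz and has volume at most
\begin{equation}\label{eq:homotopy}
C_m\int\dist(\rho(x),\rho'(x))\,(\lip\rho(x)+\lip\rho'(x))^m\,d\mu_f(x).
\end{equation}
These estimates follow from the area formula \cite{Kir94} and convexity of the metric. Convexity also shows that an $L$-Lipschitz map from the boundary of a standard $m$-simplex or $m$-cube to $X$ has a $C_mL$-Lipschitz extension, obtained by \emph{coning} along geodesics to a point of its image.

Simplicial complexes carry the $\ell^1$-metric in barycentric coordinates. If a map on a locally finite complex is $L$-Lipschitz on every simplex containing $p$, its local Lipschitz constant at $p$ is at most $CL$.

\begin{remark}\label{rem:intrinsic}
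Coning gives Lipschitz maps from the Vietoris--Rips complexes of $\Lambda$ to the spaces $X(r)$, and partitions of unity give Lipschitz maps back, with respect to the path metrics. The compositions are Lipschitz homotopic to inclusions. Hence, up to linear terms, the functions $\delta^m_{r,r'}$ can be computed in the Vietoris--Rips filtration. For a group of type $F_{m+1}$ one recovers the usual Dehn functions in this way; see \cite{ABDY13} for the comparison of their Lipschitz and cellular definitions.
\end{remark}

\subsection{Random partitions of unity}
All random maps in this article are Borel functions of their argument and of countably many independent random variables. They are continuous in the argument, so their local Lipschitz constants are jointly measurable as well.

\begin{lemma}\label{lem:partition}
Let $n\ge0$ and let $\eta\colon X\to[1,\infty)$ be $1$-Lipschitz. There are a countable locally finite complex $K$ of dimension at most $n$, points $x_v\in X$ indexed by its vertices, a random closed set $Z\subseteq X$ and a random locally Lipschitz map $\psi\colon X\smallsetminus Z\to K$ such that
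\begin{enumerate}[\upshape(i)]
\item $\dist(x,x_v)\le C\eta(x)$ for every vertex $v$ of a simplex containing $\psi(x)$;
\item each compact $\calH^{n+1}$-null set is almost surely disjoint from $Z$;
\item $\EE[(\eta(x)\lip\psi(x))^n]\le C$ for every $x\in X$.
\end{enumerate}
The constant $C$ depends on $n$ but not on $\eta$.
\end{lemma}

\begin{proof}
Symmetric spaces of non-compact type, Euclidean buildings and their products have finite Nagata dimension \cite[Sections~2 and~3]{LS05}. This means that there is an $N$ such that, for every $i\ge0$, $X$ has a cover $\mathcal U_i$ by sets of diameter at most $C2^i$, with every set of diameter at most $2^i$ meeting at most $N$ members. Consider the pairs $v=(i,U)$, $U\in\mathcal U_i$, for which $U_v:=U\cap\{2^i\le\eta<2^{i+1}\}$ is non-empty. Choose $x_v\in U_v$ and put
\[
\phi_v(x):=(1-2^{2-i}\dist(x,U_v))_+ .
\]
On the support of $\phi_v$ we have $\frac34 2^i\le\eta\le\frac94 2^i$. Hence each $x$ has a neighborhood meeting at most $3N$ supports, and the corresponding functions are $C/\eta(x)$-Lipschitz. Moreover $\max_v\phi_v=1$. Let $K$ be the $n$-skeleton of the nerve of the sets $\{\phi_v>0\}$.

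Let $w_v$ be independent and uniformly distributed in $[1,2]$. Put $y_v=w_v\phi_v$, and let $y_{(1)}(x)\ge y_{(2)}(x)\ge\dots$ be the values $y_v(x)$ in decreasing order. Define
\[
\gap:=y_{(1)}-y_{(n+2)},\qquad Z:=\{\gap=0\},\qquad
\psi_v:=\frac{(y_v-y_{(n+2)})_+}{\sum_u(y_u-y_{(n+2)})_+}.
\]
At most $n+1$ of the $\psi_v(x)$ are non-zero, so they are the coordinates of a point $\psi(x)\in K$, and (i) holds. The function $\gap$ is $C$-Lipschitz, and $\eta\lip\psi\le C/\gap$.

Suppose $\gap(x)\le t\le\frac12$. As $y_{(1)}(x)\ge1$, there are $n+2$ indices with $\phi_v(x)\ge\frac14$ whose values $y_v(x)$ lie within $t$ of each other. For each of the boundedly many choices of indices this has probability at most $(8t)^{n+1}$. Thus
\[
\PP[\gap(x)\le t]\le Ct^{n+1}\qquad(t\ge0),
\]
which gives (iii). It also shows that a compact set of diameter $t$ meets $Z$ with probability at most $Ct^{n+1}$. Summing over covers gives (ii).
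\end{proof}

As a first application we recall the Euclidean isoperimetric inequality for $X$, which goes back to Gromov and Wenger \cite{Gro83,Wen05}. We include a proof because we need it for balls and with control on the filling radius.

\begin{lemma}\label{lem:euclid}
Let $m\ge1$ and $V\ge1$. Every Lipschitz map $f\colon S^m\to X$ of volume at most $V$ has a Lipschitz extension $\bar f\colon D^{m+1}\to X$ such that $\vol\bar f\le C_mV^{(m+1)/m}$ and $\mu_{\bar f}$ is concentrated within distance $C_mV^{1/m}$ of $f(S^m)$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $m$. For $i\ge0$ apply Lemma~\ref{lem:partition} with $n=m$ and $\eta=2^i$. By Fubini's theorem there is an outcome $\psi_i$, with values in a complex $K_i$, which is defined near $f(S^m)$ and satisfies $\int(2^i\lip\psi_i)^m\,d\mu_f\le CV$. Extend $v\mapsto x_v$ to $F_i\colon K_i\to X$ by coning over successive skeleta, and put $\pi_i=F_i\circ\psi_i$ and $\pi_{-1}=\mathrm{id}$. Then $\pi_i$ moves points by at most $C2^i$, and $\lip\pi_i\le C2^i\lip\psi_i$. By \eqref{eq:homotopy}, the geodesic homotopy from $\pi_{i-1}f$ to $\pi_if$ has volume at most $C2^iV$.

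By \eqref{eq:vol} we have $\vol(\psi_jf)\le C2^{-jm}V$. For some $j$ with $2^j\le CV^{1/m}$, the map $\psi_jf$ therefore misses an interior point of each $m$-simplex of $K_j$. Push it radially into the $(m-1)$-skeleton, apply $F_j$ to this homotopy, and cone off the result in $X$. This null-homotopy of $\pi_jf$ lies in a Lipschitz image of a finite $m$-dimensional complex, so it has volume zero. Concatenating it with the homotopies for $0\le i\le j$ gives $\bar f$.
\end{proof}

\section{Reduction theory and the height function}\label{sec:height}

\subsection{Adelic reduction theory}
Fix a minimal $k$-parabolic $\bfP$ and a maximal $k$-split torus $\bfT<\bfP$. Let $\mathfrak a=X_*(\bfT)\otimes\R$, and let $\alpha_1,\dots,\alpha_l$ be the simple roots. Let $\ell\colon\bfP(\A)\to\mathfrak a$ be the homomorphism with $\chi(\ell(p))=\log\abs{\chi(p)}$ for all $k$-characters $\chi$ of $\bfP$, where $\abs\cdot$ is the idele norm. We need only the following classical statement; see \cite{God64} for number fields, \cite{Har69} for function fields, or \cite{Spr94} for both.

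\begin{theorem}\label{thm:reduction}
The quotient $\bfP(k)\backslash\ker\ell$ is compact. There are a compact set $\Omega_0\subseteq\bfG(\A)$ and a constant $C$ such that
\[
\bfG(\A)=\bfG(k)\cdot\{p\in\bfP(\A)\mid\alpha_i(\ell(p))\ge-C\text{ for all }i\}\cdot\Omega_0 .
\]
\end{theorem}

Fix $s_1\in S$ and $z\in k_{s_1}$ with $\abs z_{s_1}>1$. For $\lambda\in X_*(\bfT)$ we regard $\lambda(z)\in\bfT(k_{s_1})$ as an element of $G$. Let $T^+$ be the set of these elements with $\lambda$ dominant.

\begin{corollary}\label{cor:reduction}
There is a compact set $\Omega_1$ with $\bfG(\A)=\bfG(k)T^+\Omega_1$.
\end{corollary}

\begin{proof}
For $p$ as in the theorem there is an $a\in T^+$ such that $\ell(pa^{-1})$ lies in a fixed bounded set. The map $\ell$ has a continuous section if $k$ is a number field, and discrete image otherwise. Hence $p=\gamma\omega a$ with $\gamma\in\bfP(k)$ and $\omega$ in a fixed compact subset of $\bfP(\A)$. By dominance, $a^{-1}\omega a$ lies in a fixed compact set as well.
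\end{proof}

\subsection{The height function}
Let $\bfP_i\supseteq\bfP$ be the maximal $k$-parabolic whose unipotent radical contains the root group of $\alpha_i$. Let $\mathfrak u_i\subseteq\mathfrak g$ be the Lie algebra of this radical. Put $E_i=\bigwedge^{\dim\mathfrak u_i}\mathfrak g$, and let $e_i\in E_i(k)$ span the top exterior power of $\mathfrak u_i$. Then $\bfP_i$ acts on $e_i$ by a character $\chi_i$. On $\bfT$ it is a non-empty sum of positive roots, and
\begin{equation}\label{eq:weights}
\chi_i(\alpha_i^\vee)>0,\qquad\chi_i(\alpha_j^\vee)=0\quad(j\ne i),
\end{equation}
see \cite[Lemma~4.1]{HW22}. Define $Y_0\in\mathfrak a$ by $\alpha_i(Y_0)=1$ for all $i$. Then $\chi_i(Y_0)>0$.

Choose a $k$-basis of $E_i$ which consists of $\bfT$-weight vectors and contains $e_i$. For any place $s$ let $\norm v_s$ be the maximum of the absolute values of the coordinates of $v$. For $v\in\bfG(\A)e_i$ put $\norm v=\prod_s\norm{v_s}_s$. Every maximal $k$-parabolic has the form $\bfQ=\gamma\bfP_i\gamma^{-1}$ with $\gamma\in\bfG(k)$ and a unique $i$. The vector $e_\bfQ:=\gamma e_i$ is unique up to $k^\times$. By the product formula we may define
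\[
\beta_\bfQ(g):=-\frac{\log\norm{g^{-1}e_\bfQ}}{\chi_i(Y_0)},\qquad h(g):=\sup_\bfQ\beta_\bfQ(g)\qquad(g\in\bfG(\A)).
\]
Then $\beta_{\gamma\bfQ\gamma^{-1}}(\gamma g)=\beta_\bfQ(g)$ for $\gamma\in\bfG(k)$. Right multiplication by elements of a compact set changes all $\beta_\bfQ$ by a uniformly bounded amount. By \eqref{eq:norm},
\begin{equation}\label{eq:lipschitz}
\abs{\beta_\bfQ(gg')-\beta_\bfQ(g)}\le C(1+\dist(o,g'.o))\qquad(g'\in G).
\end{equation}
The normalization by $\chi_i(Y_0)$ plays the same role as the rescaling of Busemann functions in \cite[Section~8]{HW22}.

\begin{proposition}\label{prop:height}
The function $h$ is finite and has the following properties.
\begin{enumerate}[\upshape(i)]
\item For every $g\in G$ there is a minimal $k$-parabolic $\bfP_g$ such that $\beta_\bfQ(g)\le(1-c)h(g)+C$ for all $\bfQ$ not containing $\bfP_g$.
\item $c\,\tau(g.o)-C\le h(g)\le C\tau(g.o)$ for all $g\in G$, and $\tau$ is unbounded.
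\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Corollary~\ref{cor:reduction} and the invariance properties above, it suffices to treat $a\in T^+$, with $\bfP_a=\bfP$. Put $Y=\ell(a)$. Then $\beta_{\bfP_i}(a)=\chi_i(Y)/\chi_i(Y_0)\ge0$. Let $M$ be the maximum of these $l$ numbers.

Let $\bfQ=\gamma\bfP_i\gamma^{-1}\ne\bfP_i$. By the Bruhat decomposition \cite{BT65} we may take $\gamma=uw$, where $u$ is a rational point of the unipotent radical of $\bfP$ and $w\in\bfG(k)$ normalizes $\bfT$. Since $w\notin\bfP_i$, we have $w\chi_i\ne\chi_i$. The vector $uwe_i$ has a non-zero rational coordinate of weight $w\chi_i$, so the product formula gives
\[
\beta_\bfQ(a)\le(w\chi_i)(Y)/\chi_i(Y_0).
\]
As $\chi_i$ is dominant, $\chi_i-w\chi_i=\sum_jn_j\alpha_j$ with $n_j\ge0$. Its scalar product with $\chi_i$ is positive, so $n_i>0$ by \eqref{eq:weights}. The Weyl group being finite, we get
\begin{equation}\label{eq:gap}
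\beta_\bfQ(a)\le\beta_{\bfP_i}(a)-c\,\alpha_i(Y).
\end{equation}
In particular $h(a)=M$.

Write $MY_0-Y=\sum_jt_j\alpha_j^\vee$. Applying $\chi_j$ gives
\[
t_j\chi_j(\alpha_j^\vee)=\chi_j(Y_0)(M-\beta_{\bfP_j}(a)).
\]
So all $t_j$ are non-negative, and $M-\beta_{\bfP_i}(a)\ge ct_i$. Applying $\alpha_i$ instead gives $M-\alpha_i(Y)\le2t_i$, because $\alpha_i(\alpha_j^\vee)\le0$ for $j\ne i$. With \eqref{eq:gap} we conclude that
\[
M-\beta_\bfQ(a)\ge c\,(2t_i+\alpha_i(Y))\ge cM .
\]

(ii) Since $\Lambda\subseteq\bfG(k)(\{1\}\times W)$, the function $h$ is bounded on $\Lambda$. So $h(g)\le C\tau(g.o)$ by \eqref{eq:lipschitz}. The formula $h(a)=M$ shows that $\dist(o,a.o)\le C(1+h(a))$ on $T^+$. Hence $h$ and $\tau$ are unbounded.

For the lower bound write $g\in G$ as $\gamma a\omega$ according to Corollary~\ref{cor:reduction}. As $g$ and $a$ lie in $G$, the $G^S$-component of $\gamma$ lies in a fixed compact set. Cover this set by finitely many right translates of an identity neighborhood $O$ with $OO^{-1}\subseteq W$. From each translate that meets the projection of $\bfG(k)$ pick one rational point $f$. For one of these points, $\gamma f^{-1}\in G\times W$. Thus $\gamma.o$ is at bounded distance from $\Lambda.o$, and
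\[
\tau(g.o)\le C+\dist(o,a.o)\le C(1+h(a)).
\]
Since $\abs{h(g)-h(a)}\le C$, the claim follows.
\end{proof}

\section{Non-divergence}\label{sec:nondiv}

For $x\in X$ and $L\ge1$ let $G(x,L)$ be the set of elements of $G$ which move every point of the closed ball $B(x,L)$ by at most $1$. The goal of this section is the following estimate.

\begin{proposition}\label{prop:nondiv}
There are constants $A\ge1$ and $\kappa,C>0$ with the following property. For all $x\in X$ and $L\ge\tau(x)$ there is a probability measure $\nu_{x,L}$ on $G(x,L)$ such that
\[
\int e^{\kappa\tau(u.y)}\,d\nu_{x,L}(u)\le C\qquad\text{whenever }\dist(x,y)\ge AL .
\]
\end{proposition}

It is important that the direction from $x$ to $y$ is arbitrary. It may be singular, or lie in a single factor of $X$.

\subsection{Local structure theory}
For each $s\in S$ choose a maximal $k_s$-split torus of $\bfG$, a system of simple roots, and $z_s\in k_s$ with $\abs{z_s}_s>1$. For each simple root choose a cocharacter which pairs positively with it and trivially with the other simple roots. In total we get $d$ cocharacters $\lambda_1,\dots,\lambda_d$. If $\lambda_j$ belongs to the place $s$, put $a_j=\lambda_j(z_s)\in\bfG(k_s)\subseteq G$. These elements generate a commutative monoid $\calA$. By the Cartan decomposition (see \cite[3.3]{Tit79} for finite places) there is a compact set $\Omega\subseteq G$ with $G=\Omega\calA\Omega$.

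Let $\bfR_j$ be the $k_s$-parabolic whose Lie algebra is the sum of the non-negative weight spaces of $\lambda_j$. Let $\bfU_j$ be the unipotent radical of the opposite parabolic. Then $\bfR_j\bfU_j$ is Zariski dense in $\bfG$, and $\bfU_j$ is $k_s$-isomorphic to an affine space as a variety \cite{BT65}. Let $\nu_j$ be the uniform probability measure on the unit ball of this affine space, regarded as a measure on $G$.

Fix an embedding $\bfG\subseteq\GL_N$ and a submultiplicative norm on $\prod_{s\in S}M_N(k_s)$. For $u\in\bfU_j(k_s)$, the matrix $u-1$ has components only in weights that are non-empty sums of roots of $\bfU_j$. Such weights are negative on $\lambda_j$ and non-positive on the other chosen cocharacters at $s$. Therefore
\begin{equation}\label{eq:contract}
\norm{au^{\pm1}a^{-1}-1}\le Ce^{-cn}\qquad(u\in\operatorname{supp}\nu_j,\ a\in a_j^n\calA).
\end{equation}

\subsection{A drift inequality}

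\begin{lemma}\label{lem:drift}
There are $T\in\N$, $\kappa_0>0$ and $0<\theta<1$ such that $\varphi:=e^{\kappa_0h}$ satisfies
\[
\int\varphi(gua_j^T)\,d\nu_j(u)\le\theta\varphi(g)+C\qquad(g\in G,\ 1\le j\le d).
\]
\end{lemma}

\begin{proof}
Fix $i$ and $j$, and let $s$ be the place of $\lambda_j$. Decompose $E_i=E^{<0}\oplus E^{\ge0}$ according to the sign of the weights of $\lambda_j$. Let $\pi$ be the projection to $E^{<0}$.

We claim that for $v\in\bfG(k_s)e_i$ the polynomial map $u\mapsto\pi(u^{-1}v)$ on $\bfU_j$ is non-zero. Otherwise $\bfR_j\bfU_jv\subseteq E^{\ge0}$. By density, the span $E'$ of $\bfG v$ then lies in $E^{\ge0}$. The group $\bfG$ acts on $E'$ with determinant one, so all weights of $\lambda_j$ on $E'$ vanish. The kernel of the action on $E'$ is thus infinite. Since $\bfG$ is absolutely almost simple, it acts trivially on $E'$. This contradicts $\chi_i\ne0$ and proves the claim.

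The zero set of a non-zero polynomial is $\nu_j$-null. The lines spanned by the vectors $v\in\bfG(k_s)e_i$ form a compact set, because $\bfG(k_s)/\bfP_i(k_s)$ is compact. On this set the functions
\[
[v]\mapsto\nu_j\{u\mid\norm{\pi(u^{-1}v)}_s\le t\norm v_s\}
\]
are upper semicontinuous and decrease to $0$ as $t\to0$. By Dini's theorem they do so uniformly. Moreover $\norm{a_j^{-T}v'}_s\ge c\abs{z_s}_s^T\norm{\pi v'}_s$ for all $v'$. We apply this with $v=g_s^{-1}e_\bfQ$. It shows that there is a $c_1>0$, and for each $\eps>0$ a constant $C_\eps$, such that for all $g$, $\bfQ$, $j$ and $T\ge1$ the inequality
\begin{equation}\label{eq:drop}
\beta_\bfQ(gua_j^T)\le\beta_\bfQ(g)-2c_1T+C_\eps
\end{equation}
holds outside a set of $\nu_j$-measure at most $\eps$.

By \eqref{eq:lipschitz} there is a $C_1\ge1$ such that right multiplication by $ua_j^T$, for $u\in\operatorname{supp}\nu_j$, changes each $\beta_\bfQ$ by at most $C_1T$. So $D(u):=h(gua_j^T)-h(g)$ satisfies $\abs D\le C_1T$. Choose $\eps$ with $l\eps(c_1+C_1)\le c_1/2$, and then $T$ with $c_1T\ge\max(C_\eps,2)$.

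Suppose that $h(g)$ exceeds a sufficiently large constant. By Proposition~\ref{prop:height}(i), every $\bfQ$ not containing $\bfP_g$ satisfies $\beta_\bfQ(gua_j^T)\le h(g)-c_1T$. Applying \eqref{eq:drop} to the $l$ remaining parabolics, we find that $D\le-c_1T$ with probability at least $1-l\eps$. Hence $\int D\,d\nu_j\le-1$. Put $\kappa_0=1/(2C_1^2T^2)$. Since $e^t\le1+t+t^2$ for $\abs t\le1$, we obtain
\[
\int e^{\kappa_0D}\,d\nu_j\le1-\kappa_0/2=:\theta .
\]
For all other $g$, the integral in the lemma is bounded.
\end{proof}

\subsection{Averaging over small neighborhoods}
Put $O_\eps=\{u\in G\mid\norm{u^{\pm1}-1}\le\eps\}$. For $\eps\le1$ we have $O_\eps O_\eps\subseteq O_{3\eps}$. Each $\bfG(k_s)$ is an analytic submanifold of $M_N(k_s)$, with Haar measure given by an analytic volume form. So for $\eps\le3$ the Haar measure $\abs{O_\eps}$ is comparable to a fixed power of $\eps$.

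\begin{proof}[Proof of Proposition~\ref{prop:nondiv}]
Choose $g\in G$ with $\dist(g.o,x)\le C$ and put $\eps_0=e^{-C_0L}$. By \eqref{eq:norm} and continuity of the action, $gO_{\eps_0}g^{-1}\subseteq G(x,L)$ if the constant $C_0$ is large. Let $\nu_{x,L}$ be the normalized Haar measure on $gO_{\eps_0}g^{-1}$.

The point $y$ is at bounded distance from $g\omega a.o$ for some $\omega\in\Omega$ and $a=\prod_ja_j^{n_j}\in\calA$. Put $g'=g\omega$, so that $h(g')\le CL$. We have $\omega^{-1}O_{\eps_0}\omega\subseteq O_\eps$, where $\eps$ is a constant multiple of $\eps_0$. Enlarging $C_0$, we may assume $\eps\le1$. By Proposition~\ref{prop:height}(ii) it suffices to prove that
\begin{equation}\label{eq:goal}
\int_{O_\eps}\varphi(g'ua)\,du\le C\abs{O_\eps}.
\end{equation}

Let $M=\lceil C_2L\rceil$, with $C_2$ to be chosen, and put $q_j=\lfloor(n_j-M)_+/T\rfloor$ and $q=\sum_jq_j$. Write $a=b_0b_1\cdots b_q$, where the list $b_1,\dots,b_q$ contains $a_j^T$ exactly $q_j$ times. The exponent of $a_j$ in $b_0$ lies in $[0,M+T)$, and it is at least $M$ if $q_j>0$. Let $u_1,\dots,u_q$ be independent, where $u_i$ has law $\nu_j$ if $b_i=a_j^T$. Then
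\[
b_0u_1b_1\cdots u_qb_q=wa,\qquad w:=\prod_{i=1}^q(b_0\cdots b_{i-1})\,u_i\,(b_0\cdots b_{i-1})^{-1}.
\]
If $b_i$ is the $n$th occurrence of $a_j^T$, then $b_0\cdots b_{i-1}\in a_j^{M+n-1}\calA$. Summing the geometric series given by \eqref{eq:contract}, we get $\norm{w^{\pm1}-1}\le\exp(Ce^{-cM})-1$. We choose $C_2$ so large that this forces $w\in O_\eps$. Then $O_\eps\subseteq O_{3\eps}w$ for every outcome. Taking expectations and applying Lemma~\ref{lem:drift} $q$ times gives
\begin{align*}
\int_{O_\eps}\varphi(g'ua)\,du
&\le\int_{O_{3\eps}}\EE\,\varphi(g'ub_0u_1b_1\cdots u_qb_q)\,du\\
&\le\int_{O_{3\eps}}\bigl(\theta^q\varphi(g'ub_0)+C\bigr)\,du .
\end{align*}
By \eqref{eq:lipschitz} we have $\varphi(g'ub_0)\le e^{CL}$. On the other hand,
\[
AL\le\dist(x,y)\le C\Bigl(1+\sum_jn_j\Bigr)\le C(L+q).
\]
None of these constants depends on $A$. For large $A$ we therefore have $\theta^q\varphi(g'ub_0)\le1$, and \eqref{eq:goal} follows.
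\end{proof}

From now on $A$ and $\kappa$ denote the constants of Proposition~\ref{prop:nondiv}.

\section{Random directions}\label{sec:directions}

\subsection{Equivariant simplices at infinity}
We use the angular metric $\angle$ on the visual boundary $\partial X$, and the Borel structure of the cone topology. The function $\angle$ is lower semicontinuous for the cone topology. Let $\ray(x,\xi,t)$ be the point at distance $t$ from $x$ on the ray from $x$ to $\xi$. By \cite[Chapter~II.9]{BH99},
\begin{equation}\label{eq:ray}
\dist(\ray(x,\xi,t),\ray(x',\xi',t'))\le\dist(x,x')+\abs{t-t'}+t\,\angle(\xi,\xi').
\end{equation}

The space $(\partial X,\angle)$ is a spherical building of dimension $d-1$, see \cite{KL97}. It is CAT(1), and any two points lie in an isometric copy of the unit sphere $S^{d-1}$. The type map $\typ\colon\partial X\to\sigma$ onto the model chamber is $1$-Lipschitz and $G$-invariant. The type of a point determines the type of its antipodes.

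The next lemma is the source of the bound $d-1$ in all our positive results.

\begin{lemma}\label{lem:simplices}
For $0\le n\le d-1$ there are Borel maps $\Xi_n\colon G^{n+1}\times\Delta^n\to\partial X$ such that
\begin{enumerate}[\upshape(i)]
\item $\Xi_n(ug_0,\dots,ug_n;p)=u.\Xi_n(g_0,\dots,g_n;p)$ for $u\in G$;
\item the restriction of $\Xi_n(g_0,\dots,g_n;\cdot)$ to the $i$th facet is $\Xi_{n-1}(g_0,\dots,\widehat{g_i},\dots,g_n;\cdot)$;
\item $\Xi_n(g_0,\dots,g_n;\cdot)$ is $C$-Lipschitz.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\xi_0\in\partial X$ and put $\Xi_0(g)=g.\xi_0$. Let $1\le n\le d-1$. By induction, (ii) prescribes a map $f\colon\partial\Delta^n\to\partial X$ with uniformly bounded Lipschitz constant. For small $\eps$, the image of $\typ\circ f$ is covered by $C\eps^{-(d-2)}$ balls of radius $\eps$. The chamber $\sigma$ contains at least $c\eps^{-(d-1)}$ points at mutual distance greater than $4\eps$. We can thus fix $\eps$ and points $t_1,\dots,t_N\in\sigma$, independently of $g_0,\dots,g_n$, such that some $t_i$ always has distance greater than $\eps$ from the image of $\typ\circ f$.

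Fix points $\zeta_1,\dots,\zeta_N\in\partial X$ such that the antipodes of $\zeta_i$ have type $t_i$. A point at distance greater than $\pi-\eps$ from $g_0.\zeta_i$ is within $\eps$ of one of its antipodes. So there is an $i$ with
\[
\angle(g_0.\zeta_i,f(p))\le\pi-\eps\qquad\text{for all }p\in\partial\Delta^n .
\]
Take the least such $i$. Extend $f$ by sending the segment from the barycenter to $p$, at constant speed, to the unique geodesic from $g_0.\zeta_i$ to $f(p)$. By CAT(1) comparison the extension is uniformly Lipschitz.

The index $i$ does not change when all $g_j$ are multiplied on the left by $u$, so (i) holds. It is a Borel function of $(g_0,\dots,g_n)$, since the condition can be tested on a countable dense set of points $p$. Geodesic interpolation between non-antipodal points is Borel, because its graph is defined by equations in $\angle$. So $\Xi_n$ is Borel.
\end{proof}

\subsection{Direction fields}

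\begin{proposition}\label{prop:field}
Let $K$ be a countable simplicial complex of dimension at most $d-1$, with a point $x_v\in X$ for each vertex $v$. There are independent random elements $g_v\in G$ and a random map $\xi\colon K\to\partial X$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item On each simplex, $\xi$ is $C$-Lipschitz and depends only on the $g_v$ at its vertices.
\item Let $p\in K$, $x\in X$, $L\ge\tau(x)$ and $R\ge AL$. Suppose that $p$ lies in a simplex all of whose vertices satisfy $\dist(x,x_v)\le L$. Then
\[
\EE\,e^{\kappa\tau(\ray(x,\xi(p),R))}\le C .
\]
\end{enumerate}
The constants do not depend on $K$ or on the points $x_v$.
\end{proposition}

\begin{proof}
Fix $N$ larger than the exponential volume growth rate of $G$. Let $g_v$ have density proportional to $g\mapsto e^{-N\dist(x_v,g.o)}$ with respect to Haar measure. Order the vertices, and on the simplex $v_0<\dots<v_n$ put $\xi=\Xi_n(g_{v_0},\dots,g_{v_n};\cdot)$. Then (i) holds.

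In the situation of (ii) let $u\in G(x,L)$. For each of the at most $d$ vertices in question, $u$ moves $x_v$ by at most $1$. Hence the density of $g_v$ is at most $e^N$ times that of $ug_v$. By equivariance, the law of $\xi(p)$ is at most $e^{Nd}$ times the law of $u.\xi(p)$. Put $y=\ray(x,\xi(p),R)$. By \eqref{eq:ray}, the point $\ray(x,u.\xi(p),R)$ is within distance $1$ of $\ray(u.x,u.\xi(p),R)=u.y$. Therefore
\[
\EE\,e^{\kappa\tau(y)}\le e^{Nd+\kappa}\,\EE\,e^{\kappa\tau(u.y)} .
\]
Integrate this over $u$ with respect to $\nu_{x,L}$ and exchange the integrals. Since $\dist(x,y)=R\ge AL$, Proposition~\ref{prop:nondiv} gives the claim.
\end{proof}

\section{Retractions onto the thick part}\label{sec:retractions}

\subsection{Polynomial fillings}
We use the Lov\'asz Local Lemma in the following form \cite[Chapter~5]{AS16}. Suppose that each of finitely many events has probability at most $p$ and is independent of the family of all but at most $D$ of the others. If $ep(D+1)\le1$, then with positive probability none of the events occurs.

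Put $\eps_1=1/(8A+8)$ and $I=[0,1]$.

\begin{lemma}\label{lem:halving}
There are constants $H_0,C_1\ge1$ with the following property. Let $1\le n\le d-1$ and $H\ge H_0$. Let $f\colon I^n\to X(H)$ be $L$-Lipschitz with $f(\partial I^n)\subseteq X(\eps_1H)$. Then there is a $C_1L$-Lipschitz map $f'\colon I^n\to X(H/2)$ which agrees with $f$ on $\partial I^n$ and has distance at most $2AH$ from $f$.
\end{lemma}

\begin{proof}
If $L\le\eps_1H$, then $\tau\circ f\le2\eps_1H$ and we take $f'=f$. Otherwise put $M=\lceil\sqrt nL/(\eps_1H)\rceil\le CL/H$. Divide $I^n$ into cubes of side $1/M$ and triangulate each in the standard way. The image of each simplex has diameter at most $\eps_1H$. Apply Proposition~\ref{prop:field} to this triangulation with $x_v=f(v)$. The resulting map $\xi$ is $CM$-Lipschitz on $I^n$. Put
\[
R(p)=2A\bigl(\tau(f(p))-\eps_1H\bigr)_+,\qquad f'(p)=\ray(f(p),\xi(p),R(p)).
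\]
We have $R\le2AH$, and $R=0$ on $\partial I^n$. By \eqref{eq:ray}, $f'$ is $C_1L$-Lipschitz for every outcome.

Fix $p\in I^n$. If $\tau(f(p))\le2\eps_1H$, then $\tau(f'(p))\le(2+2A)\eps_1H=H/4$. Otherwise $R(p)\ge A\tau(f(p))$, and the vertices of a simplex containing $p$ are mapped by $f$ into $B(f(p),\tau(f(p)))$. So Proposition~\ref{prop:field}(ii) applies. In both cases
\[
\PP[\tau(f'(p))>H/4]\le Ce^{-\kappa H/4}.
\]

Each simplex has diameter at most $\eps_1H/L$, so it contains an $H/(4C_1L)$-dense subset of bounded cardinality. Fix such subsets. Call a simplex \emph{bad} if $\tau\circ f'>H/4$ at some point of its subset. This event has probability at most $Ce^{-\kappa H/4}$ and depends only on the $g_v$ at the vertices of the simplex. Each simplex meets a bounded number of others. If $H_0$ is large, the Local Lemma yields an outcome without bad simplices. For this outcome $\tau\circ f'\le H/2$.
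\end{proof}

\begin{proposition}\label{prop:polynomial}
There is a constant $b$, and for every $r\ge1$ there is an $r'$, with the following property. Let $1\le n\le d-1$, and let $f\colon\partial\Delta^n\to X(r)$ be $L$-Lipschitz with image of diameter $D$. Then $f$ extends to a $CL(1+D)^b$-Lipschitz map $\Delta^n\to X(r')$ whose image has diameter at most $C(r+D)$.
\end{proposition}

\begin{proof}
Identify $\Delta^n$ with $I^n$ by a bi-Lipschitz map, and put $r'=\max(H_0,r/\eps_1)$. Coning gives a $CL$-Lipschitz extension with image of diameter at most $2D$ and contained in $X(H)$, where $H=r+D$. As long as $H>r'$, apply Lemma~\ref{lem:halving} and replace $H$ by $H/2$. This takes at most $1+\log_2(1+D)$ steps. Each step multiplies the Lipschitz constant by at most $C_1$, and the total displacement is at most $4A(r+D)$.
\end{proof}

\subsection{The random retraction}

\begin{proof}[Proof of Theorem~\ref{thm:retraction}]
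Apply Lemma~\ref{lem:partition} with $n=d-1$ and $\eta=\tau$. It gives a complex $K$, points $x_v$, and a constant $C_0\ge1$ as in part (i) of the lemma. Let $(\psi_1,Z_1)$ and $(\psi_2,Z_2)$ be independent copies of the random map and its singular set. Let $\xi\colon K\to\partial X$ be given by Proposition~\ref{prop:field}, independently of both.

\emph{Step 1: Pushing along rays.} For $x\notin Z_1$ put
\[
\rho_1(x)=\ray\bigl(x,\xi(\psi_1(x)),AC_0\tau(x)\bigr),\qquad\Theta(x)=1+\tau(x)\lip\psi_1(x).
\]
By \eqref{eq:ray}, Lemma~\ref{lem:partition}(iii) and Proposition~\ref{prop:field} we have
\begin{equation}\label{eq:rho1}
\lip\rho_1(x)\le C\Theta(x),\qquad\EE\,\Theta(x)^{d-1}\le C,\qquad\EE\bigl[e^{\kappa\tau(\rho_1(x))}\bigm|\psi_1\bigr]\le C .
\end{equation}
Note that $\Theta$ depends only on $\psi_1$.

\emph{Step 2: A map with polynomial bounds.} For each vertex $v$ let $F(v)$ be a point of $\Lambda.o$ closest to $x_v$. Apply Proposition~\ref{prop:polynomial} to successive skeleta. We obtain constants $r_0,b'$ and a deterministic map $F\colon K\to X(r_0)$ with the following property. If the images of the vertices of a simplex form a set of diameter $D$, then on this simplex $F$ is $C(1+D)^{b'}$-Lipschitz and has image of diameter at most $C(1+D)$. Put $\rho_2=F\circ\psi_2$. For a vertex $v$ of a simplex containing $\psi_2(y)$ we have $\dist(y,F(v))\le C\tau(y)$. Therefore
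\begin{equation}\label{eq:rho2}
\dist(y,\rho_2(y))\le C\tau(y),\qquad\EE\bigl[\lip\rho_2(y)^{d-1}\bigr]\le C\tau(y)^{b'(d-1)} .
\end{equation}

\emph{Step 3: The composition.} The map $\rho_3=\rho_2\circ\rho_1$ is defined off the closed set $Z_3=Z_1\cup\rho_1^{-1}(Z_2)$. It takes values in $X(r_0)$ and moves $x$ by at most $C\tau(x)$. A compact $\calH^d$-null set $E$ almost surely misses $Z_1$. Then $\rho_1(E)$ is compact and $\calH^d$-null, so by independence it almost surely misses $Z_2$. Integrating first over $\psi_2$ using \eqref{eq:rho2}, and then over $\xi$ and $\psi_1$ using \eqref{eq:rho1}, we get
\[
\EE\bigl[\lip\rho_3(x)^{d-1}\bigr]\le C\,\EE\bigl[\Theta(x)^{d-1}\tau(\rho_1(x))^{b'(d-1)}\bigr]\le C\,\EE\,\Theta(x)^{d-1}\le C .
\]

\emph{Step 4: Interpolation with the identity.} Put $Z=Z_3\cap\{\tau\ge r+1\}$ and $t(x)=\min(1,(\tau(x)-r-1)_+)$. For $x\notin Z$ let $\rho(x)$ be the point at proportion $t(x)$ of the geodesic from $x$ to $\rho_3(x)$; this is to be read as $x$ if $t(x)=0$. Then $\rho=\rho_3$ outside $X(r+2)$. On $X(r+2)$ the map $\rho_3$ moves points by at most $Cr$. Hence $\rho$ takes values in some $X(r')$, and $\lip\rho\le\lip\rho_3+Cr$ off $Z_3$. All assertions follow.
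\end{proof}

\subsection{Infinite places}
In the presence of an infinite place the singular set can be avoided, at an exponential cost. It suffices to move points in one symmetric space factor.

\begin{proposition}\label{prop:infinite}
Suppose that $S$ contains an infinite place. For every $r$ there are an $r'$ and a locally Lipschitz map $\pi\colon X\to X(r')$ which is the identity on $X(r)$ and satisfies $\lip\pi(x)\le e^{C\tau(x)}$.
\end{proposition}

\begin{proof}
Let $s\in S$ be infinite, and write $X=X_s\times X'$, $G=\bfG(k_s)\times G'$ and $o=(o_s,o')$. By cocompactness, $X$ has a partition of unity $(\phi_j)$ of bounded multiplicity, consisting of uniformly Lipschitz functions supported within bounded distance of points $g_j.o$. Let $(\phi'_j)$ and $g'_j\in G'$ be chosen in the same way for $X'$.

We first transfer the functions $\beta_\bfQ$ to $X$. Choose a Euclidean or Hermitian norm on $E_i(k_s)$ which is invariant under the stabilizer of $o_s$. Let $\norm\cdot'$ be its $[k_s:\R]$th power; it is comparable to $\norm\cdot_s$. Fix the vectors $e_\bfQ$. The formula
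\[
b_\bfQ(g.o_s)=-\frac{\log\norm{g^{-1}e_\bfQ}'}{\chi_i(Y_0)}\qquad(g\in\bfG(k_s))
\]
defines a smooth function on $X_s$ whose differential is $\bfQ(k_s)$-invariant. Let $\beta'_\bfQ\colon G'\to\R$ be the contribution to $\beta_\bfQ$ of all places other than $s$. Put
\[
\hat\beta_\bfQ(x_s,x')=b_\bfQ(x_s)+\sum_j\phi'_j(x')\beta'_\bfQ(g'_j),\qquad\hat h=\sup_\bfQ\hat\beta_\bfQ .
\]
These functions are uniformly Lipschitz, and $\abs{\hat\beta_\bfQ(g.o)-\beta_\bfQ(g)}\le C$ for $g\in G$. In particular $c\tau-C\le\hat h\le C\tau$.

The one-parameter subgroup of $\bfT(k_s)$ in the direction $-Y_0$, suitably parametrized, gives a tangent vector at $o_s$ on which all $db_{\bfP_i}$ take the value $-1$. The shortest vector with this property is fixed by the stabilizer of $o_s$ in $\bfP(k_s)$. By the Iwasawa decomposition, $\bfP(k_s)$ is transitive on $X_s$. So this vector extends to a smooth $\bfP(k_s)$-invariant vector field $v_\bfP$. By homogeneity, $v_\bfP$ and its covariant derivative are bounded. Translating by $\bfG(k)$, we get for every minimal $k$-parabolic $\bfP'$ a field $v_{\bfP'}$ with the same bounds and with $db_\bfQ(v_{\bfP'})=-1$ for all $\bfQ\supseteq\bfP'$. Define
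\[
v(x_s,x')=\sum_j\phi_j(x_s,x')\,v_{\bfP_{g_j}}(x_s).
\]
This field is tangent to $X_s$, bounded, and Lipschitz in both variables. It has a complete flow $\Phi_t$ on $X$ which fixes the $X'$-coordinate. By Gronwall's inequality, $\Phi_t$ is $Ce^{Ct}$-Lipschitz for $t\ge0$.

By Proposition~\ref{prop:height}(i) there is an $H_1$ with the following property. If $\hat h(x)\ge H_1$ and $\hat\beta_\bfQ(x)\ge\hat h(x)-1$, then $\bfQ\supseteq\bfP_{g_j}$ for all $j$ with $\phi_j(x)\ne0$. There are thus at most $l$ such $\bfQ$, and for each of them $\hat\beta_\bfQ$ has derivative $-1$ along the flow at $x$. Near $x$, the function $\hat h$ is the maximum of these $\hat\beta_\bfQ$. Hence $\hat h$ decreases at unit speed along the flow as long as $\hat h\ge H_1$.

Choose $H\ge H_1$ with $X(r)\subseteq\{\hat h\le H\}$, and put $\pi(x)=\Phi_{(\hat h(x)-H)_+}(x)$. This is a retraction onto $\{\hat h\le H\}$, which lies in some $X(r')$, and it satisfies the stated bound.
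\end{proof}

\section{Spheres in apartments}\label{sec:spheres}

As in \cite{LY21}, the lower bounds come from round spheres in random apartments centered far from $\Lambda.o$.

\begin{lemma}\label{lem:spheres}
There is an $r_1$ such that for $0\le m\le d-1$ and all large $L$ the following exist:
\begin{enumerate}[\upshape(i)]
\item a point $x$ with $\tau(x)\ge L-1$, and a round $m$-sphere $\Sigma$ of radius $AL$ about $x$ in an apartment;
\item a Lipschitz map $f_L\colon\Sigma\to X(r_1)$ with $\vol f_L\le CL^m$;
\item a Lipschitz homotopy in $X(C\log L)$ from the inclusion of $\Sigma$ to $f_L$, of volume at most $CL^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\tau$ is unbounded, there is a point $x_0$ with $\tau(x_0)=L$. Take a round $m$-sphere $\Sigma_0$ of radius $AL$ about $x_0$ in an apartment. By Proposition~\ref{prop:nondiv} and Fubini's theorem there is a $u\in G(x_0,L)$ such that $\Sigma=u.\Sigma_0$ satisfies
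\[
\int_\Sigma e^{\kappa\tau}\,d\calH^m\le CL^m .
\]
Put $x=u.x_0$. As $\tau$ is $1$-Lipschitz, the estimate implies $\tau\le C\log L$ on $\Sigma$. Apply Theorem~\ref{thm:retraction} with $r=1$, and put $r_1=r'$. There is an outcome $\rho$ which is defined near $\Sigma$ and satisfies $\int_\Sigma\tau\,(1+\lip\rho)^m\,d\calH^m\le CL^m$. Take $f_L=\rho|_\Sigma$ and the geodesic homotopy. The assertions follow from \eqref{eq:vol}, \eqref{eq:homotopy} and Theorem~\ref{thm:retraction}(i).
\end{proof}

For symmetric spaces, the next lemma is Leuzinger's bound on higher divergence \cite{Leu00}. We need it for products with buildings.

\begin{lemma}\label{lem:divergence}
Let $L\ge2$, and let $\Sigma$ be a round $(d-1)$-sphere of radius at least $L$ about a point $x$ in an apartment.
\begin{enumerate}[\upshape(i)]
\item If $S$ contains no infinite place, then $\Sigma$ is non-trivial in $\tilde H_{d-1}(X\smallsetminus B(x,L/2))$.
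\item If $S$ contains an infinite place, then every Lipschitz $d$-chain in $X\smallsetminus B(x,L/2)$ bounding $\Sigma$ has image of $\calH^d$-measure at least $ce^{cL}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $X=X_\infty\times X_f$, separating the infinite and finite places. Accordingly write $x=(x_\infty,x_f)$, and write the apartment as $F=F_\infty\times F_f$. The retraction $X_f\to F_f$ centered at a chamber containing $x_f$ is $1$-Lipschitz and preserves the distance from $x_f$ \cite[Chapter~11]{AB08}. We may therefore replace $X_f$ by $F_f$. This proves (i).

For (ii), let $K_\infty$ be the stabilizer of $x_\infty$ in the identity component of the isometry group of $X_\infty$. Let $M_\infty<K_\infty$ be the pointwise stabilizer of $F_\infty$. Regard $F$ as a vector space with origin $x$, and let $\mathfrak C\subseteq F$ be the product of a closed Weyl chamber of $F_\infty$ with $F_f$. Every $y\in X_\infty\times F_f$ has the form $g.\rad(y)$ with $g\in K_\infty$ and a unique $\rad(y)\in\mathfrak C$. Where $\rad(y)$ is in the interior of $\mathfrak C$, the coset $\cham(y)=gM_\infty$ is unique as well, and both maps are smooth. In these polar coordinates, the directions of $K_\infty/M_\infty$ belonging to a positive root $\alpha$ are scaled by $\sinh\alpha(\rad(y))$.

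Fix a closed round ball $D$ in the unit sphere of $F$ which lies in the interior of $\mathfrak C$; for $d=1$ it is a point. Put $\vartheta=\rad/\abs{\rad}$ and
\[
Y=\{y\notin B(x,L/2)\mid\vartheta(y)\in D\}.
\]
On $Y$ we have $\lip\vartheta\le1$ and $\lip\cham\le Ce^{-c_1L}$ for a constant $c_1>0$. The set $\Sigma\cap Y$ is a disjoint union of discs, one for each element $w$ of the Weyl group of $X_\infty$. On such a disc, $\cham=wM_\infty$ and $\vartheta$ is a homeomorphism onto $D$. Choose a Lipschitz function $\chi\colon K_\infty/M_\infty\to[0,1]$ which is $1$ at $M_\infty$ and $0$ at the other points $wM_\infty$.

Let $B$ be the quotient of $D\times[0,1]$ in which $(\partial D\times[0,1])\cup(D\times\{0\})$ is collapsed to a point. It is a closed $d$-ball. The map $(\vartheta,\chi\circ\cham)\colon Y\to B$ extends continuously to the complement of $B(x,L/2)$, by sending the points outside $Y$ to the collapsed point. The extension maps $\Sigma$ to $\partial B$ with degree $\pm1$. So it maps the image $E$ of any chain bounding $\Sigma$ onto a set containing the interior of $B$.

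Consequently $(\vartheta,e^{c_1L}\chi\circ\cham)$ maps $E\cap Y$ onto a set containing $\mathring D\times(0,e^{c_1L})$. The local Lipschitz constant of this map is bounded on $Y$. Hence $\calH^d(E)\ge ce^{c_1L}$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first record a consequence of Section~\ref{sec:spheres}. Let $f_L$ be the sphere of Lemma~\ref{lem:spheres} for $m=d-1$. For large $L$, the set $X(L/3)$ contains the homotopy from $\Sigma$ to $f_L$ and is disjoint from $B(x,L/2)$. Lemma~\ref{lem:divergence} therefore gives the following.
\begin{itemize}
\item[$(*)$] If $S$ contains no infinite place, then $f_L$ is non-trivial in $\tilde H_{d-1}(X(L/3))$. Otherwise every filling of $f_L$ in $X(L/3)$ has volume at least $ce^{cL}-CL^{d-1}$.
\end{itemize}

(i) Let $1\le m\le d-1$, and let $f\colon D^m\to X$ be Lipschitz with boundary in $X(r)$. Let $\rho$ be given by Theorem~\ref{thm:retraction}. The image of $f$ is compact and $\calH^d$-null. So almost surely $\rho\circ f$ is a Lipschitz map to $X(r')$ with the same boundary values. By \eqref{eq:vol},
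\[
\EE\vol(\rho\circ f)\le\int\EE[(\lip\rho)^m]\,d\mu_f\le C_r\vol f .
\]
Some outcome thus satisfies $\vol(\rho\circ f)\le C_r\vol f$, and $\Lambda$ is undistorted up to dimension $d-1$. On the other hand, the $(d-1)$-sphere $f_L$ lies in $X(r_1)$ and bounds a ball of volume at most $CL^d$ in $X$, consisting of the homotopy and a flat ball. By $(*)$, $\Lambda$ is not undistorted up to dimension $d$.

(ii) The upper bound follows from Lemma~\ref{lem:euclid} and (i). For the lower bound take the $m$-sphere $f_L$ of Lemma~\ref{lem:spheres}. The closest point projection onto the flat $(m+1)$-ball bounded by $\Sigma$ is $1$-Lipschitz. So every filling of $\Sigma$ has volume at least $cL^{m+1}$. Hence every filling of $f_L$ has volume at least $cL^{m+1}-CL^m$, while $\vol f_L\le CL^m$.

(iii) A continuous sphere in $X(r)$ is homotopic in $X(r+1)$ to a Lipschitz sphere, by coning over a fine triangulation. If its dimension is at most $d-2$, it is then null-homotopic in some $X(r')$ depending only on $r$, by Proposition~\ref{prop:polynomial}. So $\Lambda$ is of type $F_{d-1}$. By $(*)$, the map $\tilde H_{d-1}(X(r_1))\to\tilde H_{d-1}(X(r'))$ is non-zero for every $r'\ge r_1$. So $\Lambda$ is not of type $\FP_d$.

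(iv) By Proposition~\ref{prop:infinite}, the inclusion $X(r)\to X(r')$ factors through the contractible space $X$. So $\Lambda$ is of type $F_\infty$. Let $m\ge1$, and let $f$ be a Lipschitz $m$-sphere in $X(r)$ of volume at most $V$, where $V\ge1$. Compose the filling of Lemma~\ref{lem:euclid} with $\pi$. By \eqref{eq:vol} we obtain a filling in $X(r')$ of volume at most $\exp(C_{m,r}V^{1/m})$. For $m=d-1$ the matching lower bound follows from $(*)$, since $\vol f_L\le CL^{d-1}$.
\end{proof}

\begin{remark}\label{rem:chains}
For an integral Lipschitz chain $\sum n_if_i$, replace $\mu_f$ by $\sum\abs{n_i}\mu_{f_i}$, and homotopies by the associated prism chains. The proofs of Lemma~\ref{lem:euclid} and of the upper bounds above then apply without change. The proofs of the lower bounds are already homological. So the volume estimates of Theorem~\ref{thm:main} also hold for homological distortion and homological filling functions.
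\end{remark}

\section{Reductive groups}\label{sec:reductive}

We now drop Convention~\ref{conv}. The reduction to simple groups follows \cite[Section~10]{HW22}.

\begin{proof}[Proof of Corollary~\ref{cor:reductive}]
There is a central $k$-isogeny
\[
\bfG_1=\bfZ\times\prod_iR_{k_i/k}\bfH_i\longrightarrow\bfG^0,
\]
where $\bfZ$ is a torus and $\bfH_i$ is absolutely almost simple over a finite extension $k_i$ of $k$ \cite[2.2, 6.21]{BT65}. Let $S^+$ be the union of $S$ with the set of all infinite places. Up to commensurability, an $S$-arithmetic approximate group consists of those elements of an $S^+$-arithmetic group which lie in a compact identity neighborhood at the places of $S^+\smallsetminus S$. The choice of this neighborhood does not matter \cite[Corollary~2.20]{HW22}.

The isogeny induces a homomorphism with finite kernel and finite-index image between suitable $S^+$-arithmetic subgroups of $\bfG_1$ and $\bfG$. It is proper at the places of $S^+\smallsetminus S$. Hence $\bfG_1(\calO_S)$ and $\bfG(\calO_S)$ are coarsely equivalent. Type $F_\infty$ is a coarse invariant and passes to products \cite[Corollary~2.8, Lemma~2.9]{HW22}, so it suffices to treat the factors.

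The factor $R_{k_i/k}\bfH_i$ contributes $\bfH_i(\calO_{S_i})$, where $S_i$ is the set of places of $k_i$ above $S$. This set contains an infinite place. If $\bfH_i$ is isotropic, Theorem~\ref{thm:main}(iv) applies. If it is anisotropic, then $\bfH_i(k_i)$ is cocompact in the adelic group. In that case $\bfH_i(\calO_{S_i})$ has a relatively dense quasi-orbit in the contractible model space and is of type $F_\infty$ \cite[Remark~10.1]{HW22}.

Finally, $\bfZ(\calO_{S^+})$ is a finitely generated abelian group. The quotient of $\prod_{s\in S^+\smallsetminus S}\bfZ(k_s)$ by its maximal compact subgroup is a real vector space. So $\bfZ(\calO_S)$ is commensurable to a set $\{x\in\Z^n\mid\norm{Bx}\le R\}$, where $B$ is a linear map on $\R^n$ and $R$ is large. This set is at finite Hausdorff distance from the Euclidean space $\ker B$, and is therefore of type $F_\infty$.
\end{proof}

\end{document}
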